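\documentclass[reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\ie}{\mathrm{i}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}

\begin{document}

\title[Extreme values of $L$-functions over function fields]{Extreme values of $L$-functions over function fields \\ beyond the Granville--Soundararajan prediction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove, over every finite field $\F_q$, the function field analogue of the conjecture of Granville and Soundararajan on the maximum of $|\zeta(1+\ie t)|$. Among the $q^k$ short interval characters of $\F_q[x]$ we find non-trivial $\chi$ with $|L(1,\chi)|\geq e^{\gamma}\big(\log_q k+(2/e)\sqrt{\log_q k}-O(1)\big)$, whereas the predicted second term is $\log_q\log_q k$. In characteristic two this also refutes the corresponding prediction for class numbers of hyperelliptic curves. For the least non-residue we show that the second term has exact order $\sqrt{\log_q k}$.
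\end{abstract}

\maketitle

\section{Introduction}

Let $\zeta(s)$ denote the Riemann zeta-function and $\gamma$ the Euler--Mascheroni constant. Littlewood~\cite{Littlewood} deduced from the Riemann Hypothesis that
\begin{equation}
\label{eq:Littlewood}
|\zeta(1+\ie t)|\leq \left(2e^{\gamma}+o(1)\right)\log\log t
\end{equation}
as $t\to\infty$. Later work has concerned the lower order terms, see~\cite{LLS,ChirreMolero}. The truth is expected to be half as large. By treating the numbers $p^{\ie t}$ as independent random variables, Granville and Soundararajan~\cite{GSzeta} were led in $2006$ to the conjecture
\begin{equation}
\label{eq:GS}
\max_{T\leq t\leq 2T}|\zeta(1+\ie t)| = e^{\gamma}\left(\log\log T+\log\log\log T+O(1)\right),
\end{equation}
with a precise value for the bounded term. The same shape is predicted for the largest values of Dirichlet $L$-functions at $s=1$, see~\cite{MV,GSquad}. Lower bounds of this size were obtained by the resonance method in~\cite{AMM,AMMP}.

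There is a parallel picture for polynomials over a finite field $\F_q$ of characteristic $p$. For $k\geq1$ let $\cU_k$ be the multiplicative group of power series in $1+u\F_q[[u]]$, taken modulo $u^{k+1}$. Let $\cX_k$ be its group of characters, which has order $q^k$, and let $\chi_0$ be the trivial character. For a monic $A\in\F_q[x]$ we put $A^{*}(u)=u^{\deg A}A(1/u)$ and $\chi(A)=\chi(A^{*})$. These \emph{short interval characters} go back to Hayes~\cite{Hayes}. They play the role of the functions $n^{\ie t}$ with $|t|\leq T$, where $T$ corresponds to $q^k$.\footnote{The substitution $x\mapsto 1/x$ identifies them with the even Dirichlet characters modulo $x^{k+1}$, see~\cite{KR}.} Throughout the paper we write
\[
L(s,\chi)=\sum_{A \text{ monic}}\frac{\chi(A)}{q^{s\deg A}} \qquad\text{and}\qquad \ell=\log_q k=\frac{\log k}{\log q}.
\]
For $\chi\neq\chi_0$ the function $L(s,\chi)$ is a polynomial in $q^{-s}$. The Riemann Hypothesis is Weil's theorem in this setting, and~\eqref{eq:Littlewood} becomes $|L(1,\chi)|\leq 2e^{\gamma}\ell+O(1)$.

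By a prime we mean a monic irreducible polynomial. There are $\asymp q^N/N$ primes of degree at most $N$. If the values $\chi(P)$ behaved independently, then a family of $q^k$ characters would contain a non-trivial one close to $1$ at all these primes only as long as $q^N/N\ll_q k$. The function field form of~\eqref{eq:GS} is therefore
\begin{equation}
\label{eq:GSff}
\max_{\chi\in\cX_k,\ \chi\neq\chi_0}|L(1,\chi)| = e^{\gamma}\left(\ell+\log_q \ell+O_q(1)\right).
\end{equation}
Lumley~\cite{Lumley} studied the random model for quadratic characters in odd characteristic and made the corresponding conjecture for that family. Djoki\'c, Lelas and Vre\'cica~\cite{DLV} proved a lower bound of the predicted size for characters to an irreducible modulus. Our main result shows that the second term in~\eqref{eq:GSff} is far too small.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ with the following property. Let $q$ be any prime power and let $\ell=\log_q k\geq C$. Then some character $\chi\in\cX_k$ of order $p$ satisfies
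\[
|L(1,\chi)|\geq e^{\gamma}\left(\ell+\frac{2}{e}\sqrt{\ell}-C\right).
\]
In particular, \eqref{eq:GSff} is false for every $q$.
\end{theorem}

When $q$ is even, these characters are quadratic and $L(1,\chi)$ is a normalized class number. There are $q^{O(g)}$ hyperelliptic curves of genus at most $g$ over $\F_q$. The reasoning of~\cite{MV,GSquad} thus predicts that the class number of such a curve of genus $g$ is at most $e^{\gamma}q^{g}\left(\log_q g+\log_q\log_q g+O_q(1)\right)$. This fails as well.

\begin{corollary}
\label{cor:class}
Let $q$ be even. There are hyperelliptic curves over $\F_q$ of arbitrarily large genus $g$ whose Jacobian $J$ satisfies
\[
\#J(\F_q)\geq e^{\gamma}q^{g}\left(\log_q g+\frac{2}{e}\sqrt{\log_q g}-C\right).
\]
\end{corollary}

The exceptional characters are numerous. The next theorem counts them, and it also covers the logarithmic derivative.

\begin{theorem}
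\label{thm:count}
There is an absolute constant $C$ such that, for $C\leq\Delta\leq\ell$, each of the inequalities
\[
|L(1,\chi)|\geq e^{\gamma}\left(\ell+\frac{2}{e}\sqrt{\Delta}-C\right)
\qquad\text{and}\qquad
-\Re\left\{\frac{L'}{L}(1,\chi)\right\}\geq \left(\ell+\frac{2}{e}\sqrt{\Delta}-C\right)\log q
\]
holds for at least $q^{k/q^{\Delta}}$ characters $\chi\in\cX_k$ of order $p$.
\end{theorem}

For example, if $q$ is fixed and $\Delta=(\log\ell)^3$, we obtain $q^{k^{1-o(1)}}$ characters which exceed the maximum predicted by~\eqref{eq:GSff}.

The large values come from characters which are equal to $1$ at every prime of small degree. For $\chi\neq\chi_0$ let $n(\chi)$ be the least degree of a prime $P$ with $\chi(P)\neq1$. Weil's theorem gives $n(\chi)\leq 2\ell+O(1)$, which is the analogue of Ankeny's bound~\cite{Ankeny}, while the random model suggests $n(\chi)\leq \ell+\log_q\ell+O_q(1)$. Here we can determine the order of the second term, so our construction is optimal apart from the constant $2/e$.

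\begin{theorem}
\label{thm:nonresidue}
There is an absolute constant $C$ such that, for $\ell\geq C$,
\[
\ell+\frac{2}{e}\sqrt{\ell}-C\leq \max_{\chi\in\cX_k,\ \chi\neq\chi_0} n(\chi)\leq \ell+\sqrt{2\ell}+4.
\]
\end{theorem}

Our characters are wildly ramified. The results say nothing about~\eqref{eq:GS} itself, or about the tamely ramified families in~\cite{Lumley,DLV}. They also do not decide whether the leading term in~\eqref{eq:GSff} is correct.

To prove Theorems~\ref{thm:main} and~\ref{thm:count} we split the explicit formula~\eqref{eq:explicit} at a degree $N$ somewhat larger than $\ell$. The small primes are handled by polynomials whose trace vanishes identically. Such polynomials are a familiar source of curves with many points over one finite field, see~\cite{GV,Lauter}, but we need the trace to vanish on all the fields $\F_{q^n}$ with $n\leq N$ at once. As in Stepanov's method~\cite{Stepanov}, we find an auxiliary polynomial by linear algebra. The gain comes from admitting only exponents with a small sum of digits in base $q$. This property survives reduction modulo $x^{q^n}-x$, as is well known from the theory of Reed--Muller codes~\cite{KLP}. The larger primes are discarded by positivity after summing over a group of characters, in the manner of~\cite[Section 4]{LLS} and~\cite{AMMP}.

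Section~\ref{sec:explicit} describes the characters of order $p$ and their explicit formula. The small and the large primes are treated in Sections~\ref{sec:small} and~\ref{sec:large}. We combine these estimates in Section~\ref{sec:proofs} to obtain Theorems~\ref{thm:main} and~\ref{thm:count} and Corollary~\ref{cor:class}, and we prove Theorem~\ref{thm:nonresidue} in Section~\ref{sec:nonresidue}. From now on all implied constants are absolute.

\section{The explicit formula}
\label{sec:explicit}

Let $\psi(a)=\exp\left(2\pi\ie\Tr_{\F_q/\F_p}(a)/p\right)$ for $a\in\F_q$, and write $\Tr_n$ for the trace from $\F_{q^n}$ to $\F_q$. Let $\cF_k$ be the $\F_q$-vector space spanned by the monomials $x^j$ with $1\leq j\leq k$ and $p\nmid j$. For $f\in\cF_k$ and a monic polynomial $A$ we set
\[
\chi_f(A)=\psi\Bigg(\sum_{A(\alpha)=0}f(\alpha)\Bigg),
\]
where the roots are counted with multiplicity.

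\begin{lemma}
\label{lem:characters}
The map $f\mapsto\chi_f$ is an isomorphism from $\cF_k$ onto $\left\{\chi\in\cX_k\colon \chi^p=\chi_0\right\}$.
\end{lemma}

\begin{proof}
The $j$-th power sum of the roots of $A$ is the coefficient of $u^j$ in $-u(A^{*})'/A^{*}$. For $j\leq k$ this coefficient defines a homomorphism from $\cU_k$ to $\F_q$. Hence $\chi_f\in\cX_k$ and $\chi_f^p=\chi_0$, and the map is a homomorphism. If $f\neq0$ has leading term $ax^d$, then $\chi_f(x^d-c)=\psi(dac)$, which differs from $1$ for a suitable $c\in\F_q$. So the map is injective. Finally, the $p$-th powers in $\cU_k$ are the series in $u^p$, and they form a subgroup of index $q^{k-\lfloor k/p\rfloor}=\#\cF_k$.
\end{proof}

For $f\in\cF_k$ and $n\geq1$ define
\[
S_n(f)=\sum_{\alpha\in\F_{q^n}}\psi\left(\Tr_n f(\alpha)\right).
\]
If $P$ is the minimal polynomial of $\alpha\in\F_{q^n}$ over $\F_q$, then
\begin{equation}
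\label{eq:traceprime}
\psi\left(\Tr_n f(\alpha)\right)=\chi_f(P)^{n/\deg P},
\end{equation}
so $S_n(f)$ is the usual weighted sum of $\chi_f$ over the prime powers of degree $n$. Let $f\neq0$ have degree $d$. Since $p\nmid d$, Weil's theorem\footnote{See~\cite{Weil} or~\cite[Theorems 5.36--5.38]{LN}.} provides complex numbers $\omega_1,\ldots,\omega_{d-1}$ of modulus $\sqrt{q}$ such that $S_n(f)=-\omega_1^n-\cdots-\omega_{d-1}^n$ for all $n$. In particular,
\begin{equation}
\label{eq:Weil}
|S_n(f)|\leq kq^{n/2}.
\end{equation}
The Euler product gives $L(s,\chi_f)=\exp\left(\sum_{n\geq1}S_n(f)q^{-ns}/n\right)$ for $\Re\{s\}>1$, and by~\eqref{eq:Weil} this remains valid for $\Re\{s\}>1/2$. Therefore, for $f\neq0$,
\begin{equation}
\label{eq:explicit}
\log|L(1,\chi_f)|=\sum_{n=1}^{\infty}\frac{\Re\{S_n(f)\}}{nq^n}
\qquad\text{and}\qquad
-\frac{L'}{L}(1,\chi_f)=(\log q)\sum_{n=1}^{\infty}\frac{S_n(f)}{q^n}.
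\end{equation}
We shall take $f$ from the $\F_q$-vector space
\[
\cH_{k,N}=\left\{f\in\cF_k\colon \Tr_n f(\alpha)=0 \text{ for all } n\leq N \text{ and all } \alpha\in\F_{q^n}\right\}.
\]
Its elements satisfy $S_n(f)=q^n$ for $n\leq N$. Two things remain to be done: to show that this space is large, and to control the terms with $n>N$.

\section{The sum over small primes}
\label{sec:small}

Let $\wt(j)$ be the sum of the digits of an integer $j\geq0$ in base $q$. Let $B(n,r)$ be the number of integers $0\leq j<q^n$ with $\wt(j)\leq r$, so that $B(n,r)=0$ for $r<0$. We first show that $B(n,r)$ grows slowly with $n$ when $r/n$ is small.

\begin{lemma}
\label{lem:digits}
For integers $1\leq r\leq n/10$ we have
\begin{equation}
\label{eq:digits}
\frac{r}{n}-O\left(\frac{r^2}{n^2}\right)\leq \frac{B(n-1,r-1)}{B(n,r)}\leq 1-\frac{B(n-1,r)}{B(n,r)}\leq\frac{r}{n}.
\end{equation}
\end{lemma}

\begin{proof}
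Choose $j$ uniformly among the integers counted by $B(n,r)$, and let $E\leq r$ be the mean of $\wt(j)$. Each of the $n$ digits of $j$ takes the value $d\in\{0,\ldots,q-1\}$ with probability $\pi_d=B(n-1,r-d)/B(n,r)$. Thus
\[
\pi_1\leq 1-\pi_0\leq\sum_{d}d\pi_d=\frac{E}{n}\leq\frac{r}{n},
\]
which gives the last two inequalities.

Now let $1\leq t\leq r$. An integer counted by $B(n,t-1)$ has at least $n-r$ zero digits, and changing one of them to $1$ produces an integer counted by $B(n,t)$. Each of the latter arises at most $r$ times. Hence $B(n,t-1)\leq\eta B(n,t)$ with $\eta=r/(n-r)\leq1/9$, and so $B(n,r-d)\leq\eta^dB(n,r)$ for all $d\geq0$. It follows that $\pi_d\leq\eta^d$ and
\[
r-E=\sum_{d\geq1}\frac{B(n,r-d)}{B(n,r)}\leq\frac{\eta}{1-\eta}.
\]
Consequently $\pi_1=E/n-\sum_{d\geq2}d\pi_d\geq r/n-O\left(\eta/n+\eta^2\right)$, and the first inequality follows.
\end{proof}

The following auxiliary polynomial is the main step of the paper.

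\begin{lemma}
\label{lem:auxiliary}
There are absolute constants $C_1>0$ and $h_0$ with the following property. Let $h$ and $m$ be integers with $h_0\leq h\leq m$, and put
\begin{equation}
\label{eq:N}
N=m+\left\lfloor\frac{2}{e}\sqrt{h}-C_1\right\rfloor.
\end{equation}
Then there are polynomials $\phi_0,\ldots,\phi_{h-1}\in\F_q[x]$, not all zero, involving only exponents $j<q^m$ with $j\equiv1\pmod q$, such that
\[
\Phi(x)=\sum_{i=0}^{h-1}\phi_i(x)^{q^i}
\]
vanishes on $\F_{q^n}$ for every $n\leq N$.
\end{lemma}

\begin{proof}
Write $G=N-m$. We shall fix $C_1$ first and then take $h_0$ large enough, so we may assume that $0\leq G\leq(2/e)\sqrt{h}$. The implied constants below do not depend on $C_1$. Let
\[
r=\left\lceil\frac{em}{\sqrt{h}}\right\rceil \qquad\text{and}\qquad v=\frac{r}{m}.
\]
Since $h\leq m$, we have $r\geq e\sqrt{m}$ and
\begin{equation}
\label{eq:v}
\frac{e}{\sqrt{h}}\leq v\leq\frac{e}{\sqrt{h}}+\frac{1}{h}\leq\frac{1}{20},\qquad \frac{G}{m}\ll v,\qquad vG\ll1.
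\end{equation}

In each $\phi_i$ we allow only those exponents $j<q^m$ with $j\equiv1\pmod q$ and $\wt(j)\leq r$. By~\eqref{eq:digits}, the number of unknown coefficients is
\begin{equation}
\label{eq:unknowns}
U=hB(m-1,r-1)\geq\left(1-O(v)\right)hvB(m,r).
\end{equation}
Because $\phi_i(x)^{q^i}=\phi_i\big(x^{q^i}\big)$, the polynomial $\Phi$ depends $\F_q$-linearly on these unknowns, and each of its exponents has digit sum at most $r$.

If $j=j_0+q^nj_1$ with $0\leq j_0<q^n$ and $j_1\geq1$, then $x^j$ and $x^{j_0+j_1}$ agree on $\F_{q^n}$. Moreover $j_0+j_1<j$ and $\wt(j_0+j_1)\leq\wt(j_0)+\wt(j_1)=\wt(j)$. Repeating this step, we see that the restriction of $\Phi$ to $\F_{q^n}$ lies in the $\F_q$-span of the monomials $x^j$ with $j<q^n$ and $\wt(j)\leq r$. The required vanishing therefore amounts to at most
\[
V=\sum_{n=1}^{N}B(n,r)
\]
homogeneous linear equations over $\F_q$. It suffices to prove that $V<U$.

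For $m/2<n\leq N$ we have $v-O(v^2)\leq r/n\leq2v$ by~\eqref{eq:v}. So~\eqref{eq:digits} gives
\[
B(n-1,r)\leq\left(1-v+O(v^2)\right)B(n,r).
\]
Summing a geometric series, we find that these $n$ contribute at most $\left(1+O(v)\right)v^{-1}B(N,r)$ to $V$. By the same inequality, the terms with $n\leq m/2$ contribute at most
\[
mB\left(\lfloor m/2\rfloor,r\right)\leq m\left(1-\frac{v}{2}\right)^{m/2}B(N,r)\leq me^{-r/4}B(N,r)\leq B(N,r).
\]
Next, for $n>m$ the last inequality in~\eqref{eq:digits} gives $B(n,r)\leq(1-v)^{-1}B(n-1,r)$, whence $B(N,r)\leq e^{vG+O(v)}B(m,r)$. Altogether,
\begin{equation}
\label{eq:equations}
V\leq\frac{e^{vG+O(v)}}{v}B(m,r).
\end{equation}
By~\eqref{eq:N} and~\eqref{eq:v} we have $hv^2\geq e^2$ and $vG\leq2-C_1v+O(v)$. Comparing~\eqref{eq:unknowns} with~\eqref{eq:equations}, we obtain
\[
\frac{V}{U}\leq\frac{e^{vG+O(v)}}{hv^2}\leq e^{-C_1v+O(v)}.
\]
This is less than $1$ when $C_1$ is sufficiently large.
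\end{proof}

\begin{remark}
Without the restriction $\wt(j)\leq r$ there would be $hq^{m-1}$ unknowns and about $q^N$ equations, and the argument would reach only $N=m+\log_q h-O(1)$. For $h$ and $m$ close to $\ell$ this is exactly the size predicted in~\eqref{eq:GSff}. With the restriction, each further degree multiplies the number of equations by about $1+v$ instead of $q$.
\end{remark}

A single auxiliary polynomial already produces many elements of $\cH_{k,N}$.

\begin{lemma}
\label{lem:dimension}
Let $h$, $m$ and $N$ be as in Lemma~\ref{lem:auxiliary}, and let $k\geq q^{m+1}$. Then $\dim\cH_{k,N}\geq q^{m-h}-h$.
\end{lemma}

\begin{proof}
For $z\in\F_q[x]$ with $\deg z<q^{m-h}$ put
\[
f_z=\sum_{i=0}^{h-1}\phi_i\,z^{q^{h-i}}.
\]
Every exponent of $f_z$ is congruent to $1$ modulo $q$ and is smaller than $2q^m\leq k$. Thus $f_z\in\cF_k$. The trace is invariant under taking $q$-th powers, so for $n\leq N$ and $\alpha\in\F_{q^n}$ we get
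\[
\Tr_n f_z(\alpha)=\sum_{i=0}^{h-1}\Tr_n\left(\phi_i(\alpha)^{q^i}z(\alpha)^{q^h}\right)=\Tr_n\left(\Phi(\alpha)z(\alpha)^{q^h}\right)=0.
\]
Hence $z\mapsto f_z$ is an $\F_q$-linear map from a space of dimension $q^{m-h}$ to $\cH_{k,N}$. Its kernel consists of roots of $\sum_i\phi_iZ^{q^{h-i}}$, which is a non-zero polynomial in $Z$ of degree at most $q^h$ over the field $\F_q(x)$. The kernel therefore has dimension at most $h$.
\end{proof}

\section{The sum over large primes}
\label{sec:large}

For $N<n\leq2\ell$ the estimate~\eqref{eq:Weil} is no better than the trivial one, and these terms could in principle cancel what was gained in Section~\ref{sec:small}. The group structure of $\cH_{k,N}$ rules this out for many $f$.

\begin{lemma}
\label{lem:large}
Let $N\geq1$, and let $0\leq w_n\leq1$ for $n>N$. Then at least $\#\cH_{k,N}/(2\ell+1)-1$ non-zero polynomials $f\in\cH_{k,N}$ satisfy
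\begin{equation}
\label{eq:large}
\sum_{n>N}w_n\frac{\Re\{S_n(f)\}}{q^n}\geq-5.
\end{equation}
\end{lemma}

\begin{proof}
Write $\cH=\cH_{k,N}$, and for every $f\in\cH$, including $f=0$, let
\[
R(f)=\sum_{N<n\leq2\ell}w_n\frac{\Re\{S_n(f)\}}{q^n}.
\]
Clearly $R(f)\leq2\ell$. For fixed $n$ and $\alpha\in\F_{q^n}$, the map $f\mapsto\psi\left(\Tr_nf(\alpha)\right)$ is a character of $\cH$, so its sum over $\cH$ is either $0$ or $\#\cH$. It follows that $\sum_{f\in\cH}R(f)\geq0$. If $K$ is the number of $f\in\cH$ with $R(f)\geq-1$, then $0\leq2\ell K-(\#\cH-K)$, that is, $K\geq\#\cH/(2\ell+1)$. For $f\neq0$ the remaining terms are bounded with~\eqref{eq:Weil}:
\[
\sum_{n>2\ell}\frac{|S_n(f)|}{q^n}\leq\sum_{n>2\ell}q^{\ell-n/2}\leq\frac{1}{1-q^{-1/2}}<4. \qedhere
\]
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:count}}
\label{sec:proofs}

We now choose the parameters. Theorem~\ref{thm:main} is contained in the case $\Delta=\ell$ of Theorem~\ref{thm:count}.

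\begin{proof}[Proof of Theorem~\ref{thm:count}]
Take
\[
m=\lfloor\ell\rfloor-1\qquad\text{and}\qquad h=\left\lfloor\min\left\{\Delta,\ell-\sqrt{\ell}\right\}\right\rfloor-4.
\]
Then $q^{m+1}\leq k$, and $h_0\leq h\leq m$ provided that $C$ is large. Since $\Delta\leq\ell$, we have $\sqrt{h}\geq\sqrt{\Delta}-O(1)$. So the integer $N$ in~\eqref{eq:N} satisfies
\begin{equation}
\label{eq:Nlower}
N\geq\ell+\frac{2}{e}\sqrt{\Delta}-O(1).
\end{equation}
Also $m-h\geq\max\big\{\ell-\Delta,\sqrt{\ell}\big\}+2$, and hence
\[
q^{m-h}\geq4\max\left\{\frac{k}{q^{\Delta}},2^{\sqrt{\ell}}\right\}\geq\frac{k}{q^{\Delta}}+3\ell
\]
for $\ell\geq16$. Lemma~\ref{lem:dimension} now yields
\begin{equation}
\label{eq:dimlower}
\dim\cH_{k,N}\geq\frac{k}{q^{\Delta}}+2\ell.
\end{equation}
As $q^{2\ell}\geq2(2\ell+1)$, Lemma~\ref{lem:large} supplies, for any choice of weights, at least $q^{k/q^{\Delta}}$ non-zero $f\in\cH_{k,N}$ satisfying~\eqref{eq:large}. By Lemma~\ref{lem:characters}, the corresponding characters $\chi_f$ are distinct and have order $p$.

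First take $w_n=N/n$. For these $f$, the first formula in~\eqref{eq:explicit} gives
\[
\log|L(1,\chi_f)|\geq\sum_{n\leq N}\frac{1}{n}-\frac{5}{N}\geq\log N+\gamma-\frac{5}{N},
\]
and thus $|L(1,\chi_f)|\geq e^{\gamma}(N-5)$. Taking $w_n=1$ instead, the second formula gives
\[
-\Re\left\{\frac{L'}{L}(1,\chi_f)\right\}\geq(N-5)\log q.
\]
Both assertions now follow from~\eqref{eq:Nlower}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
Let $\chi_f$ be a character provided by Theorem~\ref{thm:main}. The degree of $f$ is odd, say $2g+1\leq k$. The smooth projective model of $y^2+y=f(x)$ has genus $g$ and one point at infinity, so it has $q^n+1+S_n(f)$ points over $\F_{q^n}$. The numerator of its zeta-function is therefore $L(s,\chi_f)$. The class number formula and the functional equation\footnote{See~\cite[Theorem 5.1.15]{Stichtenoth}.} give
\[
\#J(\F_q)=L(0,\chi_f)=q^gL(1,\chi_f).
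\]
Since $L(1,\chi_f)$ tends to infinity with $k$ and there are only finitely many polynomials of each degree, $g$ also tends to infinity. The stated inequality follows because $g\leq k$.
\end{proof}

\section{Proof of Theorem~\ref{thm:nonresidue}}
\label{sec:nonresidue}

The upper bound rests on the fact that vanishing traces over several consecutive fields force long runs of zero digits in the degree.

\begin{lemma}
\label{lem:gaps}
Let $F=\sum_jc(j)x^j\in\F_q[x]$ be non-zero, with $c(j)=0$ whenever $q\mid j$, and suppose that $\deg F$ has $M$ digits in base $q$. Let $G\geq1$ be an integer. If $\Tr_nF(\alpha)=0$ for all $\alpha\in\F_{q^n}$ and all $M<n\leq M+G$, then
\[
M\geq\frac{(G+1)(G+2)}{2}.
\]
\end{lemma}

\begin{proof}
We write integers as words in base $q$, starting from the least significant digit, and $0^a$ stands for a run of $a$ zeros. Since $q\nmid\deg F$, the word of $\deg F$ has the form
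\[
d_10^{a_1}d_20^{a_2}\cdots d_{t-1}0^{a_{t-1}}d_t
\]
with non-zero digits $d_i$ and with $a_i\geq0$. Here $M=t+a_1+\cdots+a_{t-1}$.

For a vector $b=(b_1,\ldots,b_t)$ of non-negative integers, consider the word $W(b)=d_10^{b_1}\cdots d_t0^{b_t}$, whose length is $\nu(b)=t+b_1+\cdots+b_t$. For $1\leq i\leq t$ let $j_i(b)$ be the integer represented by the cyclic rotation
\[
d_{i+1}0^{b_{i+1}}\cdots d_i0^{b_i}
\]
of $W(b)$, the indices being read modulo $t$. The final run $0^{b_i}$ does not affect the value. So $j_i(b)$ is independent of $b_i$, and it has exactly $\nu(b)-b_i$ digits.

Suppose that $n=\nu(b)$ lies in $(M,M+G]$. On $\F_{q^n}$, raising a monomial $x^j$ with $j<q^n$ to the $q$-th power rotates the $n$-digit word of $j$ by one place. Hence $\Tr_nF$ agrees on $\F_{q^n}$ with a polynomial of degree less than $q^n$, in which the monomial with word $W(b)$ has as its coefficient the sum of $c$ over the $n$ rotations of $W(b)$. This polynomial has $q^n$ roots, so it is zero. Rotations beginning with a zero digit represent multiples of $q$ and contribute nothing. We conclude that
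\begin{equation}
\label{eq:relation}
\sum_{i=1}^{t}c\left(j_i(b)\right)=0\qquad\text{whenever } M<\nu(b)\leq M+G.
\end{equation}

We claim that, for each integer $1\leq\lambda\leq G$, the set $I=\{i<t\colon a_i\geq\lambda\}$ has more than $G-\lambda$ elements. Suppose instead that $\#I\leq G-\lambda$. For $S\subseteq I$, let $b^S$ be obtained from $(a_1,\ldots,a_{t-1},\lambda)$ by adding $1$ to each coordinate in $S$. Then $\nu(b^S)=M+\lambda+\#S$ lies in $(M,M+G]$, and~\eqref{eq:relation} gives
\[
\sum_{i=1}^{t}\sum_{S\subseteq I}(-1)^{\#S}c\left(j_i(b^S)\right)=0.
\]
If $i\in I$, the inner sum cancels in pairs, because $j_i(b)$ is independent of $b_i$. If $i<t$ and $i\notin I$, then $j_i(b^S)$ has $M+\lambda+\#S-a_i>M$ digits, and every term is zero. Finally, $j_t(b^S)$ has $M+\#S$ digits, so for $i=t$ only the empty set contributes, and $j_t(b^{\emptyset})=\deg F$. Thus the leading coefficient of $F$ is zero, a contradiction.

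The claim shows that $t-1\geq G$, and that the $G$ largest of the numbers $a_i$ are at least $G,G-1,\ldots,1$, respectively. Hence $M\geq G+1+G(G+1)/2$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonresidue}]
By~\eqref{eq:Nlower} and~\eqref{eq:dimlower} with $\Delta=\ell$, there is a non-zero $f\in\cH_{k,N}$ with $N\geq\ell+(2/e)\sqrt{\ell}-O(1)$. Then $\chi_f\neq\chi_0$, and $n(\chi_f)>N$ by~\eqref{eq:traceprime}. This is the lower bound.

Now let $\chi\in\cX_k$ be non-trivial. Since $\cX_k$ is a $p$-group, some power of $\chi$ has order $p$. By Lemma~\ref{lem:characters} this power equals $\chi_f$ for a non-zero $f\in\cF_k$, and clearly $n(\chi)\leq n(\chi_f)$. Put
\[
F=f+f^p+f^{p^2}+\cdots+f^{q/p},
\]
so that $F=f$ when $q=p$. The exponents of $f^{p^i}$ are exactly divisible by $p^i$. Hence no cancellation occurs in this sum, and no exponent of $F$ is divisible by $q$. Since $\deg F<qk$, the number $M$ of its digits is less than $\ell+2$. For $n<n(\chi_f)$ and $\alpha\in\F_{q^n}$, formula~\eqref{eq:traceprime} shows that
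\[
\Tr_nF(\alpha)=\Tr_{\F_{q^n}/\F_p}f(\alpha)=0.
\]
If $G=n(\chi_f)-1-M$ is positive, Lemma~\ref{lem:gaps} gives $G+1\leq\sqrt{2M}$, and otherwise this inequality is trivial. Therefore
\[
n(\chi)\leq M+\sqrt{2M}\leq\ell+2+\sqrt{2\ell+4}\leq\ell+\sqrt{2\ell}+4. \qedhere
\]
\end{proof}

\end{document}
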